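\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title[Termination on rationally connected varieties]{Termination of pseudoeffective flips on rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

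\begin{abstract}
We prove, in all dimensions, that every Minimal Model Program for a pseudoeffective klt pair on a rationally connected variety terminates. On an arbitrary projective variety, we show that the same statement follows from the cone conjecture for $K$-trivial varieties of dimension at most $\dim Z-\kappa(Z)$, where $Z$ is the base of the maximal rationally connected fibration.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The termination conjecture predicts that there is no infinite sequence of flips, no matter how the extremal rays are chosen. Together with the existence of good minimal models, it says that the Minimal Model Program (MMP) turns any pair $(X,\Delta)$ with $K_X+\Delta$ pseudoeffective into a pair with a semiample log canonical divisor.

Lazi\'c and Xie have studied both halves of this picture. In \cite{LX24} they consider pairs of Kodaira dimension zero and, with a view towards good models, prove rigidity statements for the components of the divisor $D\geq0$ with $K_X+\Delta\sim_\R D$. In \cite{LX23} they ask when the termination of one MMP implies the termination of all of them. Good models have now been shown to exist \cite{OAI26a,HJL26}, and hence $D$ is rigid by \cite[Section 3]{LX24}. For pseudoeffective pairs, termination is the problem that remains.

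Flips terminate in dimension at most four, see \cite{OAI26b}, and therefore for pseudoeffective fivefolds by the method of \cite{Bir07}. In arbitrary dimension, Han, Qi and Zhuang \cite{HQZ25} bounded the singularities in any MMP of a klt pair for which $\Delta$ or $K_X+\Delta$ is big, and Hashizume \cite{Has26} proved termination in that case. Bigness supplies a large linear system whose singularities can only improve along the MMP. In Kodaira dimension zero, that linear system shrinks to the single rigid divisor $D$.

The goal of this paper is to dispense with bigness. Our first main result does so on all rationally connected varieties.

\begin{thm}\label{thm:main1}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair such that $K_X+\Delta$ is pseudoeffective. If $X$ is rationally connected, then every $(K_X+\Delta)$-MMP terminates.
\end{thm}

The second main result concerns arbitrary varieties. Here a \emph{$K$-trivial variety} is a projective $\Q$-factorial variety $F$ with canonical singularities such that $K_F\sim0$ and $H^1(F,\OO_F)=0$.

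\begin{thm}\label{thm:main2}
Assume the cone conjecture for $K$-trivial varieties of dimension at most $d$.

Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair such that $K_X+\Delta$ is pseudoeffective, and let $Z$ be a smooth projective model of the base of the maximal rationally connected fibration of $X$. If $\kappa(Z)\geq\dim Z-d$, then every $(K_X+\Delta)$-MMP terminates. Moreover, the Cartier indices of all Weil divisors on all varieties occurring in these MMPs are uniformly bounded.
\end{thm}

The assumption holds for $d=2$, so Theorem \ref{thm:main2} is unconditional when $\kappa(Z)\geq\dim Z-2$. Theorem \ref{thm:general} extends it to some pairs which are not pseudoeffective. We do not prove termination for log canonical pairs or for general non-pseudoeffective pairs. Our proofs rely on three recent preprint results: the existence of good models \cite{OAI26a,HJL26}, Landi's lower semicontinuity of minimal log discrepancies \cite{Lan26}, and F.~Xu's proof of the cone conjecture for rationally connected Calabi--Yau pairs \cite{Xu26}. They are stated in Section \ref{sec:prelim}.

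The proof has two parts. Let $F$ be the generic fibre of the Iitaka fibration. Even when $X$ is rationally connected, $F$ can be a Calabi--Yau manifold of large dimension, to which \cite{Xu26} does not apply. In Section \ref{sec:rc} we show that the divisors on $F$ which come from $X$ nevertheless satisfy a weak form of the cone conjecture, on a finite cover of $F$. In Section \ref{sec:volumes} we use this to bound local volumes along the MMP, which is the strategy of \cite{HQZ25}. We move an ample divisor on a given step of the MMP into a fixed polyhedral cone. The main difficulty is that it may land arbitrarily close to a face of non-big divisors. We overcome this by Proposition \ref{pro:descent}, an approximate form of Boucksom's theorem that positive currents in a pulled back class are pullbacks, see \cite[Proposition 4.1]{LX24}.

\section{Preliminaries}\label{sec:prelim}

Varieties are complex unless another field is specified, and we follow the terminology of \cite{KM98}. Boundaries are effective $\R$-divisors. A \emph{fibration} is a surjective morphism with connected fibres between normal projective varieties. Rational connectedness always refers to a smooth model.

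\subsection{Valuations}

A \emph{valuation} is a positive rational multiple $v=c\ord_E$ of the order of vanishing along a prime divisor $E$ over a variety. Its log discrepancy is $A_{X,\Delta}(v):=c\big(1+a(E,X,\Delta)\big)$, and $A_X:=A_{X,0}$. We write $v(D)$ for the value of $v$ on an $\R$-Cartier divisor $D$.

\begin{lem}\label{lem:izumi}
Let $W$ be a smooth projective variety.
\begin{enumerate}[\normalfont (a)]
\item For each $\R$-divisor $L$ on $W$ there is a constant $C$ such that $|w(L)|\leq CA_W(w)$ and $w(D)\leq CA_W(w)$ for all valuations $w$ and all $0\leq D\sim_\R L$.
\item Let $(X,\Delta)$ be a projective sub-klt sub-pair and let $\C(X)\subseteq\C(W)$ be a finite extension. Then the ratio $A_{X,\Delta}(w|_{\C(X)})/A_W(w)$ lies between two positive constants.
\end{enumerate}
\end{lem}

\begin{proof}
The multiplicities of $D$ at all points are bounded by its degree, and hence its log canonical threshold is bounded from below. Writing $L$ as a difference of effective divisors, we obtain (a).

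For (b), after passing to a higher smooth model and comparing it with both $W$ and $X$, we may assume that $W\to X$ is a morphism. The crepant pullback $(W,\Delta_W)$ is sub-klt, and
$$A_{X,\Delta}(w|_{\C(X)})=A_W(w)-w(\Delta_W)$$
by the proof of \cite[Proposition 5.20]{KM98}. The upper bound follows from (a). The lower bound holds because $(W,(1+\varepsilon)\Delta_W)$ is sub-klt for small $\varepsilon>0$.
\end{proof}

\subsection{Calabi--Yau pairs}

Let $k$ be a finitely generated extension of $\C$. Its algebraic closure $\bar k$ is abstractly isomorphic to $\C$, so algebraic results on complex varieties apply over $\bar k$. A \emph{Calabi--Yau pair} over $k$ or $\bar k$ is a projective, geometrically integral klt pair $(F,B)$ such that $B$ is a $\Q$-divisor and $K_F+B\sim_\Q0$. We denote by $\PsAut(F,B)$ the group of birational automorphisms of $F$ over the ground field which are isomorphisms in codimension one and preserve $B$.

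A \emph{cover} is a finite surjective morphism $\theta\colon\widetilde F\to F$ which is \'etale in codimension one, with $\widetilde F$ normal and integral. Then $(\widetilde F,\theta^*B)$ is a Calabi--Yau pair over its \emph{field of constants} $H^0(\widetilde F,\OO_{\widetilde F})$.

We say that a $\Q$-factorial Calabi--Yau pair $(F,B)$ over $\bar k$ satisfies the \emph{cone conjecture} if the effective movable cone $\overline{\operatorname{Mov}}(F)\cap\operatorname{Eff}(F)$ is the union of the $\PsAut(F,B)$-translates of a rational polyhedral cone. In that case the image of $\PsAut(F,B)$ in $\operatorname{GL}(N^1(F)_\R)$ is finitely generated by \cite[Proposition 4.1 and Corollary 4.15]{Loo14}.

\begin{thm}\label{thm:cone}
The cone conjecture holds if $\dim F\leq2$ \cite{Kaw97,Tot10}, if $F$ is an abelian variety \cite{PS12}, and if $F$ is rationally connected \cite[Theorem 1.3]{Xu26}.
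\end{thm}

The last case uses the existence of good models, which we recall below. The next result is \cite[Theorem 1.2]{MW21}, combined with \cite[Corollary 8.4]{Kaw85}.

\begin{thm}\label{thm:decomposition}
Every Calabi--Yau pair $(F,B)$ over $\bar k$ has a cover $R\times Z\to F$ such that $R$ is rationally connected, $Z$ has canonical singularities, $K_Z\sim0$, and the pullback of $B$ comes from $R$. Moreover, $Z$ has a cover $J\times Z'$, where $J$ is an abelian variety and $H^1(Z',\OO_{Z'})=0$.
\end{thm}

\subsection{Good models}

By \cite{OAI26a,HJL26}, every projective log canonical pair with pseudoeffective log canonical divisor has a good minimal model. In particular, log canonical rings of projective log canonical pairs with rational boundaries are finitely generated.

Let $(X,B)$ be a projective $\Q$-factorial klt pair with $K_X+B$ pseudoeffective. Fix a good model $\varphi\colon X\dashrightarrow Y$ and a fibration $f\colon Y\to T$ such that $K_Y+\varphi_*B\sim_\R f^*M$, where $M$ is ample. After perturbing its coefficients without changing its support, the restriction of $\varphi_*B$ makes the generic fibre of $f$ into a Calabi--Yau pair over $\C(T)$. We call it a \emph{Calabi--Yau fibre} of $(X,B)$.

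\begin{lem}\label{lem:support}
If a prime divisor $P$ on $X$ is contracted by $\varphi$ or does not dominate $T$, then $P$ is a component of a divisor $0\leq D\sim_\R K_X+B$.
\end{lem}

\begin{proof}
We have $K_X+B\sim_\R\varphi^*f^*M+N$, where $N\geq0$ contains all contracted divisors in its support. An effective representative of $M$ can be chosen to contain any proper subvariety of $T$.
\end{proof}

\subsection{Local volumes and termination}

Let $x$ be a closed point of a $\Q$-factorial klt variety $X$ of dimension $n$. If $v=\ord_E$ has centre $x$, set $\mathfrak a_t(v):=\{\phi\in\OO_{X,x}\mid v(\phi)\geq t\}$, and
$$\vol(v):=\lim_{t\to\infty}\frac{\ell(\OO_{X,x}/\mathfrak a_t(v))}{t^n/n!},\qquad \hvol(x,X):=\inf_v A_X(v)^n\vol(v).$$
By \cite{LiX20}, this is the usual local volume. By \cite[Corollary 1.4]{XZ21}, every Weil divisor has Cartier index at most $n^n/\hvol(x,X)$ at $x$.

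Let $(X,\Delta)$ be a $\Q$-factorial klt pair. The function $x\mapsto\mld_x(X,\Delta)$ on closed points is constructible, and for a general closed point $x$ in the closure of a point $\xi$ we have
\begin{equation}\label{eq:mld}
\mld_x(X,\Delta)=\mld_\xi(X,\Delta)+\dim\bar\xi,
\end{equation}
see \cite{Amb99}. By \cite[Theorem 1.1]{Lan26}, this function is lower semicontinuous, and in particular at most $n$. It is enough to know this for rational $\Delta$: semicontinuity says that the right-hand side of \eqref{eq:mld} does not increase under specialisation of $\xi$, and that expression is continuous in $\Delta$.

The following is Shokurov's argument \cite{Sho04}, in the form which we need.

\begin{prop}\label{pro:shokurov}
A sequence of flips $(X_i,\Delta_i)\dashrightarrow(X_{i+1},\Delta_{i+1})$ of projective $\Q$-factorial klt pairs is finite if the Cartier indices of all Weil divisors on all $X_i$ are uniformly bounded.
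\end{prop}

\begin{proof}
Assume that the sequence is infinite. By \cite[Lemma 2.2]{HQZ25}, the bound on the indices implies that the log discrepancies of the pairs $(X_i,\Delta_i)$ take only finitely many values in $[0,n]$, where $n=\dim X_i$.

Let $N_i\subseteq X_i$ and $N_i^+\subseteq X_{i+1}$ be the flipping and the flipped loci. After discarding finitely many flips, there are numbers $a$ and $e$ such that all points of all $N_i$ have minimal log discrepancy at least $a$, and for infinitely many $i$ equality holds at the generic point of an $e$-dimensional subvariety $S_i\subseteq N_i$. By \cite[Lemma 3.38]{KM98}, all points of $N_i^+$ have minimal log discrepancy greater than $a$.

Let $V_i\subseteq X_i$ be the closed set where $\mld_x\leq a+e$. By \eqref{eq:mld} we have $S_i\subseteq V_i$, and $V_{i+1}\cap N_i^+$ contains no subvariety of dimension $e$. Moreover, $V_i\setminus N_i\simeq V_{i+1}\setminus N_i^+$. Let $b(V)$ be the dimension of the span of algebraic cycles in the Borel--Moore homology group $H_{2e}(V,\Q)$. The localisation sequence gives
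$$b(V_{i+1})=b(V_{i+1}\setminus N_i^+)=b(V_i\setminus N_i)\leq b(V_i).$$
The inequality is strict whenever $S_i$ exists, since $[S_i]\neq0$ on the projective scheme $V_i$. This is a contradiction.
\end{proof}

\section{Tame divisors}\label{sec:tame}

Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair. A \emph{descendant} of $(X,\Delta)$ is a birational contraction $X\dashrightarrow X'$ to a projective $\Q$-factorial variety such that $A_{X',\Delta'}\geq A_{X,\Delta}$. Here a prime denotes the pushforward to $X'$. All varieties in a $(K_X+\Delta)$-MMP are descendants, and every descendant satisfies
\begin{equation}\label{eq:monotone}
A_{X,\Delta}(v)\leq A_{X'}(v)-v(\Delta')\leq A_{X'}(v).
\end{equation}

\begin{dfn}
An $\R$-divisor $D$ on $X$ is \emph{tame} if there is a constant $C$ such that $|v(D')|\leq CA_{X'}(v)$ for all descendants $X'$ and all valuations $v$.
\end{dfn}

The next lemma is a variant of the monotonicity of log canonical thresholds used in \cite{Bir07,HQZ25}.

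\begin{lem}\label{lem:tame}
Tame divisors form a real vector space which contains $K_X$, $\Delta$ and all principal divisors. Every component of an effective tame divisor is tame.
\end{lem}

\begin{proof}
The map $D\mapsto v(D')$ is linear, and it is nonnegative on effective divisors. Hence tame divisors form a vector space and the last statement holds. The divisor $\Delta$ is tame by \eqref{eq:monotone}. For a rational function $\phi$ we have $v\big((\ddiv\phi)'\big)=v(\phi)$, so $\ddiv\phi$ is tame by Lemma \ref{lem:izumi} and \eqref{eq:monotone}. Finally, $A_{X'}(v)+v(K_{X'})=A_X(v)+v(K_X)$, so $K_X$ is tame for the same reason.
\end{proof}

\section{Divisors and fibrations}\label{sec:fibrations}

In this section we show that an effective divisor whose class is at bounded distance from a pullback has the same singularities as a pullback, up to a bounded error. The point is that the error does not depend on the divisor $M$ below.

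\begin{prop}\label{pro:descent}
Let $p\colon W\to S$ be a fibration with $W$ smooth, let $L$ be an ample Cartier divisor on $S$, and let $\mathcal K\subseteq N^1(W)_\R$ be bounded. Then there are a positive integer $c$ and a constant $C$ with the following property.

Let $M$ be a Cartier divisor on $S$, let $D\geq0$ be a $\Q$-divisor on $W$ such that the class of $D-p^*M$ lies in $\mathcal K$, and let $\mathcal V$ be a finite set of valuations. Then there is a divisor $0\leq D_S\sim M+cL$ such that
$$|w(D)-w(p^*D_S)|\leq CA_W(w)\quad\text{for all }w\in\mathcal V.$$
\end{prop}

\begin{proof}
The constants in this proof are independent of $M$, $D$ and $\mathcal V$. For a finite-dimensional space $U\neq0$ of rational functions, $w(U)$ denotes the minimum of $w$ on $U$.

\medskip

\emph{Step 1.}
We first replace $D$ by a linear system, as in Demailly's approximation of currents. By Nadel vanishing and Castelnuovo--Mumford regularity \cite[Proposition 9.4.26]{Laz04}, there is a Cartier divisor $N$, depending only on $W$ and $\mathcal K$, such that $\OO_W(p^*M+N)\otimes\mathcal J(D)$ is globally generated. Let $U\subseteq\C(W)$ be its space of sections. Then
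\begin{equation}\label{eq:multiplier}
w(D)-A_W(w)\leq w(U)+w(p^*M+N)\leq w(D).
\end{equation}
Indeed, the middle term is $w(\mathcal J(D))$. The first inequality follows from the definition of the multiplier ideal. The second follows from subadditivity, which gives $\OO_W(-mD)\subseteq\mathcal J(D)^m$ for divisible $m$.

\medskip

\emph{Step 2.}
Fix a basis $\tau_1,\dots,\tau_r\in\C(W)$ of the generic stalk of $p_*\OO_W(N)$ over $\C(S)$. Each $\sigma\in U$ has a unique expression
$$\sigma=\sum\beta_i(\sigma)\tau_i\quad\text{with }\beta_i(\sigma)\in\C(S).$$
Since $p_*\OO_W(N)$ is coherent, there is a fixed divisor $0\leq G\sim cL$ such that each $\beta_i$ maps $p_*\OO_W(N)$ into $\OO_S(G)$. Hence the space $U_S$ spanned by all the $\beta_i(\sigma)$ lies in $H^0(S,M+G)$. We claim that
\begin{equation}\label{eq:content}
|w(U)-w(U_S)|\leq CA_W(w).
\end{equation}
One direction follows from $w(U)\geq w(U_S)+\min w(\tau_i)$ and Lemma \ref{lem:izumi}(a).

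For the other, let $\mathcal D$ be the ring of operators on $\C(W)$ generated by multiplications and by derivations over $\C(S)$. Then $\C(W)$ is a simple $\mathcal D$-module. Its endomorphism ring is $\C(S)$, because $\C(S)$ is algebraically closed in $\C(W)$. By the Jacobson density theorem there are $\delta_i\in\mathcal D$ such that $\delta_i\tau_i=1$ and $\delta_i\tau_j=0$ for $j\neq i$. Thus $\beta_i(\sigma)=\delta_i\sigma$, and it suffices to show that each $\delta\in\mathcal D$ satisfies
$$w(\delta\sigma)\geq w(\sigma)-C_\delta A_W(w)\quad\text{for all }w\text{ and all }\sigma\in\C(W).$$
We may check this on generators. For multiplications it is Lemma \ref{lem:izumi}(a). Let $\delta$ be a derivation, viewed as a rational vector field on $W$ with polar divisor $P$, and let $E$ be a prime divisor on a smooth model $W'\to W$. By Cramer's rule, $\delta$ has a pole of order at most $\ord_E(P)+\ord_E(K_{W'/W})$ along $E$. Therefore, $\delta$ lowers $\ord_E$ by at most $\ord_E(P)+A_W(\ord_E)$, which proves \eqref{eq:content}.

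\medskip

\emph{Step 3.}
A general $\beta\in U_S$ satisfies $w(\beta)=w(U_S)$ for all $w\in\mathcal V$. Set $D_S:=\ddiv\beta+M+G$. We conclude by \eqref{eq:multiplier} and \eqref{eq:content}, and by Lemma \ref{lem:izumi}(a) applied to $N$ and $p^*G$.
\end{proof}

\section{Polyhedral Calabi--Yau pairs}\label{sec:polyhedral}

In this section and the next, $k$ is a finitely generated extension of $\C$. A Weil $\Q$-divisor is \emph{mobile} if some positive multiple moves without fixed components. It is \emph{big} if some positive multiple defines a generically finite map.

\begin{dfn}\label{dfn:polyhedral}
A Calabi--Yau pair $(F,B)$ over $k$ is \emph{polyhedral} if there are a cover $\theta\colon\widetilde F\to F$ and effective divisors $D_1,\dots,D_r$ on $\widetilde F$ with the following property: for every big mobile divisor $H$ on $F$ there are $g\in\PsAut(\widetilde F,\theta^*B)$ and rational numbers $s_i\geq0$ such that
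$$g^*\theta^*H\sim_\Q\sum s_iD_i.$$
\end{dfn}

Note that only divisors $H$ defined over $k$ are considered.

\begin{rem}\label{rem:polyhedral}
(a) Polyhedrality is invariant under isomorphisms in codimension one, and a pair with a polyhedral cover is polyhedral. In the definition we may enlarge the field of constants of $\widetilde F$ by a finite extension. We may also require that $g$ lie in a given subgroup of finite index, after adding finitely many translates of the $D_i$.

(b) Let $R$ and $Z$ underlie Calabi--Yau pairs over $k$, and assume that $H^1(R,\OO_R)=0$. Then
$$\Cl(R\times Z)_\Q=\Cl(R)_\Q\oplus\Cl(Z)_\Q.$$
Over $\bar k$ this follows by passing to resolutions, and then we take Galois invariants. By the K\"unneth formula, both components of a big mobile class are big and mobile. In particular, if both pairs are polyhedral, then so is their product.
\end{rem}

\begin{lem}\label{lem:examples}
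Let $(F,B)$ be a Calabi--Yau pair over $k$. If $F_{\bar k}$ is rationally connected, or if the cone conjecture holds for $K$-trivial varieties of dimension at most $\dim F$, then $(F,B)$ is polyhedral.
\end{lem}

\begin{proof}
We may replace $k$ by finite extensions. By Theorems \ref{thm:cone} and \ref{thm:decomposition} and by Remark \ref{rem:polyhedral}, it suffices to treat two cases.

In the first, $H^1(F,\OO_F)=0$, and $(F,B)_{\bar k}$ is $\Q$-factorial and satisfies the cone conjecture. Choose effective divisors spanning the polyhedral cone, and finitely many pseudoautomorphisms generating the image of $\PsAut$ in $\operatorname{GL}(N^1(F_{\bar k})_\R)$. We may assume that they are defined over $k$. Since numerical and $\Q$-linear equivalence agree on $F$, the pair is polyhedral.

In the second case, $F$ is an abelian variety. Here we use the Mordell--Weil group, as Kawamata does in \cite{Kaw97}. We may assume that all endomorphisms of $F_{\bar k}$ are defined over $k$, as are effective divisors $L_1,\dots,L_r$ spanning the polyhedral cone. By the Lang--N\'eron theorem, $F(k)$ is generated by a divisible subgroup and finitely many points $a_1,\dots,a_m$.

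Let $H$ be big, hence ample. After applying an automorphism we have $H\equiv L:=\sum s_iL_i$ with rational $s_i\geq0$. Write $t_a$ for the translation by $a$, and $\phi_L(a):=t_a^*L-L$. As $L$ is ample, we have $H\sim_\Q L+\phi_L(a)$ for some $a\in F(k)\otimes\Q$. After a translation by a point of $F(k)$, we may assume that $a=\sum c_ja_j$ with $0\leq c_j<1$. Then $H$ is $\Q$-linearly equivalent to a nonnegative combination of the finitely many divisors $t_b^*L_i$, where $b$ runs over the sums of subsets of $\{a_1,\dots,a_m\}$.
\end{proof}

Next, we control the action of pseudoautomorphisms on a total space.

\begin{lem}\label{lem:invariance}
Let $(F,B)$ be a Calabi--Yau pair over $k$. Let $\pi\colon W\to T$ be a fibration of smooth complex varieties with $\C(T)=k$, whose generic fibre is a log resolution of $(F,B)$. Then there are a constant $C$ and a divisor $\Theta\geq0$ on $T$ such that $\pi$ is smooth over $T\setminus\Theta$, and for all $g\in\PsAut(F,B)$:
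\begin{enumerate}[\normalfont (a)]
\item $A_W(gw)\leq CA_W(w)$ for all valuations $w$,
\item $g$ fixes $\ord_Q$ for each vertical prime divisor $Q\not\subseteq\pi^{-1}(\Theta)$ on $W$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $r>0$ and a rational $r$-canonical form $\omega$ on $W$ such that $B_W:=-\frac1r\ddiv\omega$ restricts to the crepant pullback of $B$ on the generic fibre. Then $g^*\omega=c_g\omega$ with $c_g\in k^*$. On a general fibre $W_t$, the induced form $\omega_t$ satisfies $0<\int|\omega_t|^{2/r}<\infty$ by the klt condition. This integral is birationally invariant, so $|c_g(t)|=1$ for general $t$. Hence $c_g$ is constant, and $A_{W,B_W}$ is $g$-invariant.

Choose $\Theta$ such that $(W,B_W)$ is relatively log smooth over $T\setminus\Theta$. For $m\gg0$ the sub-pair $(W,B_W-m\pi^*\Theta)$ is sub-klt, and its log discrepancies are $g$-invariant. Thus (a) follows from Lemma \ref{lem:izumi}(b).

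For (b), the sub-pair $(W,B_W+Q)$ is sub-plt over the generic point of the divisor $\pi(Q)$. Hence $\ord_Q$ is the only valuation $w$ with $w|_k=\ord_{\pi(Q)}$ and $A_{W,B_W}(w)=1$. Both conditions are $g$-invariant.
\end{proof}

\begin{lem}\label{lem:lifting}
Let $(F,B)$ be a Calabi--Yau pair over $k$. Let $\widehat F\to F$ be a finite surjective morphism from a normal integral scheme, \'etale in codimension one outside $\Supp B$. Then the elements of a subgroup of finite index in $\PsAut(F,B)$ lift to pseudoautomorphisms of $\widehat F$ over its field of constants.
\end{lem}

\begin{proof}
Take $W$ and $\Theta$ as in Lemma \ref{lem:invariance}. Remove from $W$ the set $\pi^{-1}(\Theta)$, as well as the closures of the exceptional divisors over $F$ and of the components of $B$, and call the result $W^\circ$. After enlarging $\Theta$, the extension $k(\widehat F)/k(F)$ is unramified over $W^\circ$.

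By Lemma \ref{lem:invariance}(b), the group $\PsAut(F,B)$ permutes the prime divisors of $W^\circ$. By the purity of the branch locus, it therefore permutes the isomorphism classes of connected \'etale covers of $W^\circ$ of a given degree. There are finitely many of these, since $\pi_1(W^\circ)$ is finitely generated. Thus a subgroup of finite index lifts to $k(\widehat F)$. The lifts permute the prime divisors of $\widehat F$, and they act on its field of constants through a finite group.
\end{proof}

Finally, we record a standard consequence of finite generation.

\begin{lem}\label{lem:zariski}
Let $(F,B)$ be a Calabi--Yau pair over $k$ and let $D_1,\dots,D_r$ be effective Cartier divisors on $F$. Then there are a log resolution $\mu\colon F^\sharp\to F$ and basepoint free divisors $L_1,\dots,L_m$ on $F^\sharp$ with the following property. If a big $\Q$-divisor $D\geq0$ is $\Q$-linearly equivalent to a nonnegative rational combination of the $D_i$, then there are a big $\Q$-divisor $D^\sharp$ and rational numbers $s_j\geq0$ such that
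$$0\leq D^\sharp\leq\mu^*D\quad\text{and}\quad D^\sharp\sim_\Q\sum s_jL_j.$$
\end{lem}

\begin{proof}
Consider $q\colon P:=\mathbb P\big(\bigoplus\OO_F(D_i)\big)\to F$. Let $\Sigma$ be the sum of the coordinate hyperplanes, and let $G\in|\OO_P(1)|$ be given by the equations of $D_1,\dots,D_r$. As $G$ contains no stratum of $\Sigma$, the pair $(P,\Sigma+q^*B+\delta G)$ is log canonical for small rational $\delta>0$. Its log canonical divisor is $\Q$-linearly equivalent to $\delta G$. Hence the multigraded section ring of $D_1,\dots,D_r$ is finitely generated.

By \cite[Proposition 4.7]{ELMNP06}, the cone spanned by the $D_i$ is then a finite union of cones, each spanned by Cartier divisors $G_j$ such that the base ideals $\mathfrak b(\sum n_jG_j)$ and $\prod\mathfrak b(G_j)^{n_j}$ have the same integral closure for all integers $n_j\geq0$. Let $\mu$ resolve all the $\mathfrak b(G_j)$, and let $L_j$ and $N_j$ be the mobile and fixed parts of $|\mu^*G_j|$. If $D\sim_\Q\sum s_jG_j$ within one of these cones, then $D^\sharp:=\mu^*D-\sum s_jN_j$ is effective. Its divisible multiples have the same sections as those of $\mu^*D$, so it is big.
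\end{proof}

\section{Polyhedrality and rational connectedness}\label{sec:rc}

A \emph{total space} of a variety $F$ over $k$ is a smooth complex projective variety with function field $k(F)$. The following is the first of the two main ingredients of the paper. When the total space is rationally connected, it applies with $d=0$ and is unconditional.

\begin{thm}\label{thm:polyhedral}
Assume the cone conjecture for $K$-trivial varieties of dimension at most $d$.

Let $(F,B)$ be a Calabi--Yau pair over $k$, and let $V$ be a smooth projective model of the base of the maximal rationally connected fibration of its total space. If $\kappa(V)\geq\dim V-d$, then $(F,B)$ is polyhedral.
\end{thm}

We need a Galois version of Theorem \ref{thm:decomposition}.

\begin{lem}\label{lem:galois}
Let $(F,B)$ be a Calabi--Yau pair over $k$. Then there are a finite extension $k_1/k$ and a Galois cover $R\times_{k_1}Z\to F$ such that $R$ and $Z$ are as in the first sentence of Theorem \ref{thm:decomposition}, and the Galois group acts through actions on the two factors.
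\end{lem}

\begin{proof}
Choose $R\times Z$ over $\bar k$ with $\dim R$ minimal. Then every cover of $R$ is rationally connected, since otherwise we could decompose it further. Descend $R\times Z$ to a finite extension $k_1$, and let $\widehat F\to F$ be its Galois closure, with group $G$. We may assume that $k_1$ is the field of constants of $\widehat F$. Let $\widehat F\to\widehat R$ and $\widehat F\to\widehat Z$ be the Stein factorisations of the two projections.

We claim that every $\gamma\in G$ descends to $\widehat R$ and to $\widehat Z$. To see this, extend $\gamma$ semilinearly to $\widehat F\times_{k_1}\bar k$. A subgroup of finite index in a product of groups contains a product of subgroups of finite index. Applying this to the fundamental groups of the smooth loci, we see that $\widehat F\times_{k_1}\bar k$ is dominated by $R_1\times Z_1$, where $R_1$ and $Z_1$ are covers of $R$ and $Z$. Composing with $\gamma$, we obtain a finite surjective morphism of schemes
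$$(\alpha,\beta)\colon R_1\times Z_1\to\widehat R_{\bar k}\times\widehat Z_{\bar k}.$$
As $R_1$ is rationally connected and $\widehat Z$ is not uniruled, $\beta$ factors through $Z_1$. The pullback by $\alpha$ of an ample divisor is a sum of semiample divisors $M_1$ and $M_2$ coming from $R_1$ and $Z_1$. The divisor $M_1$ is ample because $(\alpha,\beta)$ is finite. Since $\kappa(M_1)+\kappa(M_2)=\dim\widehat R=\dim R_1$, the divisor $M_2$ is torsion, and $\alpha$ factors through $R_1$. The claim follows.

The function field of $\widehat R\times_{k_1}\widehat Z$ is therefore $G$-stable, and it contains that of $R\times_{k_1}Z$. Hence $\widehat F=\widehat R\times_{k_1}\widehat Z$, and this is the required cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polyhedral}]
We argue by induction on the dimension of the total space. The statement is trivial when $\dim F=0$.

\medskip

\emph{Step 1.}
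Assume first that $B\neq0$. Take $R\times_{k_1}Z\to F$ as in Lemma \ref{lem:galois}, with Galois group $G$. Then $\dim R>0$. Let $q\colon Z\to Z_0:=Z/G$ be the quotient, and let $B_0$ be the divisor with $K_Z=q^*(K_{Z_0}+B_0)$ given by the ramification formula. Then $(Z_0,B_0)$ is a Calabi--Yau pair over $k$.

The geometric fibres of $F\to Z_0$ are images of $R$. Thus the total space of $Z_0$ has smaller dimension than that of $F$, and by \cite{GHS03} the base of its maximal rationally connected fibration is again $V$. By induction, $(Z_0,B_0)$ is polyhedral, with respect to a cover $\widetilde Z_0\to Z_0$.

Let $\widetilde Z$ be the normalisation of a dominant component of $Z\times_{Z_0}\widetilde Z_0$. It is a cover of $Z$, and $\widetilde Z\to\widetilde Z_0$ is \'etale in codimension one outside the preimage of $B_0$. By Lemma \ref{lem:lifting} and Remark \ref{rem:polyhedral}(a), the pullback to $\widetilde Z$ of any big mobile divisor on $Z_0$ can be moved by a pseudoautomorphism of $\widetilde Z$ into the cone spanned by finitely many fixed effective divisors. By Lemma \ref{lem:examples}, the pair on $R$ is polyhedral, with respect to a cover $\widetilde R$. We may assume that $\widetilde R$ and $\widetilde Z$ have the same field of constants.

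Now let $H$ be big and mobile on $F$. By Remark \ref{rem:polyhedral}(b), its pullback to $R\times Z$ is uniquely a sum of big mobile classes $H_R$ and $H_Z$ from the factors. By uniqueness, $H_Z$ is $G$-invariant. Hence $H_Z\sim_\Q q^*H_0$, where $H_0:=q_*H_Z/\deg q$ is big and mobile. Acting on each factor separately, we see that the cover $\widetilde R\times\widetilde Z\to F$ satisfies Definition \ref{dfn:polyhedral}.

\medskip

\emph{Step 2.}
Assume that $B=0$ and that $F$ is not canonical. Let $F'\to F$ be the canonical modification and let $(F',B')$ be the crepant pullback of $(F,0)$. By the Negativity lemma, $B'$ is effective and nonzero, and its support is the exceptional locus. By Step 1, $(F',B')$ is polyhedral with respect to a cover $\theta\colon\widetilde F'\to F'$.

The normalisation $\widetilde F$ of $F$ in the function field of $\widetilde F'$ is a cover of $F$, and $\PsAut(\widetilde F',\theta^*B')$ acts on it by pseudoautomorphisms. Every big mobile class on $F$ is the pushforward of a big mobile class on $F'$. Pushing forward to $\widetilde F$ shows that $(F,0)$ is polyhedral.

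\medskip

\emph{Step 3.}
From now on, $B=0$ and $F$ is canonical. If the total space is not uniruled, then it is birational to $V$. Since $\kappa(F)=0$, easy addition gives $\kappa(V)\leq\dim V-\dim F$. Thus $\dim F\leq d$, and we conclude by Lemma \ref{lem:examples}.

\medskip

\emph{Step 4a.}
It remains to consider a uniruled total space. We construct a larger Calabi--Yau fibre with nonzero boundary. For this we use a pseudoeffective threshold, in the spirit of \cite[Section 8]{DHP13}.

After replacing $F$ by a small modification, we may assume by \cite{BCHM10} that it is the generic fibre of a fibration $f\colon Y\to T\subseteq\mathbb P^N$, where $Y$ is $\Q$-factorial and canonical. Let $M$ be a hyperplane section of $T$. The divisor $K_Y$ is not pseudoeffective, but it is $\Q$-linearly equivalent to a vertical divisor. Hence there is a smallest $t>0$ such that $K_Y+tf^*M$ is pseudoeffective.

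Take general coordinates $x_0,\dots,x_N$ on $\mathbb P^N$, and set $\phi_i:=x_i/x_0$ for $i\geq1$. These functions generate $k$ over $\C$. Choose a vertical divisor $0\leq B_Y\sim_\R tf^*M$ such that $(Y,B_Y)$ is klt and
\begin{equation}\label{eq:units}
\Supp\ddiv\phi_i\cup\Supp\ddiv(1-\phi_i)\subseteq\Supp B_Y\quad\text{for all }i.
\end{equation}
Let $(F',B')$ be a Calabi--Yau fibre of $(Y,B_Y)$, defined over a field $k'\subseteq\C(Y)$. We have $B'\neq0$. Indeed, otherwise Lemma \ref{lem:support} would give $0\leq D\sim_\R K_Y+B_Y$ with $\Supp B_Y\subseteq\Supp D$, contrary to the minimality of $t$.

Every effective divisor $\R$-linearly equivalent to $K_Y+B_Y$ is vertical over $T$. Hence, by Lemma \ref{lem:support}, every prime divisor of $F$ is a prime divisor of $F'$. Consequently, nonzero elements of $k'$ have no zeros or poles on $F$, so $k'\subseteq k$. As a good model extracts no divisors, the prime divisors of $F$ are exactly those prime divisors of $F'$ whose valuations are trivial on $k$.

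\medskip

\emph{Step 4b.}
The pair $(F',B')$ has the same total space as $F$. By Step 1, it is polyhedral with respect to a cover $\theta\colon\widetilde F'\to F'$. Let $\widetilde F$ be the normalisation of $F$ in the function field of $\widetilde F'$. It is a cover of $F$ by Step 4a.

Let $\Gamma\subseteq\PsAut(\widetilde F',\theta^*B')$ be the subgroup of finite index which fixes each component of $\theta^*B'$. By \eqref{eq:units}, each $g\in\Gamma$ multiplies $\phi_i$ and $1-\phi_i$ by constants $c$ and $c'$ of $\widetilde F'$, so that
$$1-c\phi_i=c'(1-\phi_i).$$
Either $\phi_i$ is itself a constant of $\widetilde F'$, or $c=c'=1$. In both cases $g$ fixes $\phi_i$. Therefore, $\Gamma$ acts trivially on $k$, and so it permutes the prime divisors of $\widetilde F$. After passing to a subgroup of finite index, we have $\Gamma\subseteq\PsAut(\widetilde F,0)$.

Let $H$ be big and mobile on $F$, and let $m$ be sufficiently divisible. The products of a $k$-basis of $H^0(F,mH)$ with $1,\phi_1,\dots,\phi_N$ span a linear system on $F'$. Its mobile part $H'$ is big, and it restricts to $mH$ on $F$. Apply Definition \ref{dfn:polyhedral} to $H'$ with $g\in\Gamma$, and discard all prime divisors which are not divisors of $\widetilde F$. This shows that $(F,0)$ is polyhedral.
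\end{proof}

\section{Local volumes along the MMP}\label{sec:volumes}

We now come to the second main ingredient. The function $h$ in its proof is a kind of height, and the way we bound it is modelled on Runge's method for integral points.

\begin{thm}\label{thm:volume}
Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair. Let $B\geq0$ be a tame divisor such that $(X,B)$ is klt and $K_X+B$ is pseudoeffective. Assume that a Calabi--Yau fibre of $(X,B)$ is polyhedral. Then there is $\varepsilon>0$ such that $\hvol(x,X')\geq\varepsilon$ for all descendants $X'$ of $(X,\Delta)$ and all closed points $x\in X'$.
\end{thm}

\begin{proof}
Set $n:=\dim X$. The letter $C$ denotes positive constants which depend only on $(X,\Delta)$ and on the data fixed in Step 1.

\medskip

\emph{Step 1.}
Let $(F,B_F)$ be the Calabi--Yau fibre. Take $\theta\colon\widetilde F\to F$ and $D_1,\dots,D_r$ as in Definition \ref{dfn:polyhedral}, and set $\Gamma:=\PsAut(\widetilde F,\theta^*B_F)$. After replacing $\widetilde F$ by a small $\Q$-factorialisation and the $D_i$ by multiples, we may apply Lemma \ref{lem:zariski}. We obtain $\mu\colon F^\sharp\to\widetilde F$ and $L_1,\dots,L_m$.

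Choose a fibration $\pi\colon W\to T$ of smooth complex varieties with generic fibre $F^\sharp$. After blowing up $W$, the $L_j$ extend to basepoint free divisors on $W$, which we denote by the same letters. Take $\Theta$ as in Lemma \ref{lem:invariance}, enlarge it to be very ample, and set $L_0:=\pi^*\Theta$. If $T$ is a point, then $L_0=0$.

Let $\iota\colon\C(X)\hookrightarrow\C(W)$ be the natural extension, let $e$ be its degree, and set $\iota_g:=g^*\circ\iota$ for $g\in\Gamma$. Lemmas \ref{lem:izumi}(b) and \ref{lem:invariance}(a) give
\begin{equation}\label{eq:uniform}
A_W(w)\leq CA_{X,\Delta}(w\circ\iota_g)\quad\text{for all $g\in\Gamma$ and all $w$}.
\end{equation}

Call a prime divisor on $W$ \emph{ordinary} if it comes from a prime divisor of $\widetilde F$, or if it is vertical and not contained in $\Supp L_0$. By Lemma \ref{lem:invariance}(b), the group $\Gamma$ permutes the ordinary divisors. Let $\mathcal E$ be the set of prime divisors $P$ on $X$ such that some extension of $\ord_P$ along $\iota$ does not correspond to an ordinary divisor. This set is finite, and it does not change if we replace $\iota$ by $\iota_g$. No member of $\mathcal E$ is a prime divisor of $F$. Hence, by Lemmas \ref{lem:support} and \ref{lem:tame}, all members of $\mathcal E$ are tame.

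\medskip

\emph{Step 2.}
Fix a descendant $X'$, a closed point $x\in X'$, and a valuation $v=\ord_E$ with centre $x$. Set $a:=A_{X'}(v)$. We must bound $a^n\vol(v)$ from below.

Let $H\geq0$ be a very ample divisor on $X'$ which does not pass through $x$. Its pullback $H_F$ by $F\dashrightarrow X'$ is big and mobile. Choose $g\in\Gamma$ for $H_F$ as in Definition \ref{dfn:polyhedral}. From now on we view $\C(W)$ as an extension of $\C(X')$ via $\iota_g$. By Lemma \ref{lem:zariski}, there is a big divisor $D^\sharp$ on $F^\sharp$ such that
$$0\leq D^\sharp\leq\mu^*g^*\theta^*H_F\quad\text{and}\quad D^\sharp\sim_\Q s_1L_1+\dots+s_lL_l.$$
Here we have reordered the $L_j$ so that $s_1\geq\dots\geq s_l>0$. There are only finitely many such orderings, so this does not affect the constants.

Over $T\setminus\Theta$, every vertical divisor is a pullback. Thus, by adding to the closure of $D^\sharp$ a suitable effective divisor supported on $L_0$, we obtain
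\begin{equation}\label{eq:D}
0\leq D\sim_\Q\pi^*M+s_1L_1+\dots+s_lL_l
\end{equation}
for some $\Q$-divisor $M$ on $T$.

Let $\rho\colon\widehat X\to X'$ be the normalisation of $X'$ in $\C(W)$. Let $\mathcal Q$ be the set of prime divisors on $\widehat X$ lying over strict transforms of members of $\mathcal E$. Every prime divisor $Q\notin\mathcal Q$ on $\widehat X$ is an ordinary divisor of $W$. If it is vertical, then it does not occur in $D$. If it is horizontal, then $\ord_Q(D)\leq\ord_Q(\rho^*H)$. Therefore,
\begin{equation}\label{eq:integral}
\ord_Q(D)=\ord_Q(L_0)=0\quad\text{if }Q\notin\mathcal Q\text{ and }x\in\rho(Q).
\end{equation}

\medskip

\emph{Step 3.}
Let $u_i$ be the extensions of $v$ to $\C(W)$ and let $e_i$ be their local degrees, so that $\sum e_i=e$. For a $\Q$-divisor $G$ on $W$, define
\begin{align*}
h(G)&:=\sum_{Q\subseteq\widehat X}v(\rho_*Q)\ord_Q(G)-\sum e_iu_i(G),\\
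\lambda(G)&:=\sum_{Q\in\mathcal Q}v(\rho_*Q)\ord_Q(G)-\sum e_iu_i(G),
\end{align*}
where the first sum runs over all prime divisors of $\widehat X$. These linear functions have the following properties.
\begin{enumerate}[\normalfont (i)]
\item The function $h$ is invariant under $\Q$-linear equivalence. Indeed, for $G=\ddiv\sigma$, both sums equal the value of $v$ on the norm of $\sigma$.
\item If $G$ is semiample, then $h(G)\geq0$. Indeed, a general effective representative of $G$ contains none of the centres of the $u_i$.
\item If $G\geq0$, then $\lambda(G)\leq h(G)$. Equality holds for $G=D$ and $G=L_0$ by \eqref{eq:integral}, since $v(\rho_*Q)=0$ when $x\notin\rho(Q)$.
\item We have $\lambda=\sum_{w\in\mathcal V}c_ww$ for a finite set $\mathcal V$ of valuations, with $\sum|c_w|A_W(w)\leq Ca$.
\end{enumerate}
To see (iv), note that $\mathcal Q$ has at most $e|\mathcal E|$ elements. For $Q\in\mathcal Q$ we have $v(\rho_*Q)\leq Ca$ by tameness, and $A_W(\ord_Q)\leq C$ by \eqref{eq:uniform}. Moreover, \eqref{eq:monotone} and \eqref{eq:uniform} give
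\begin{equation}\label{eq:ui}
A_W(u_i)\leq Ca.
\end{equation}

\medskip

\emph{Step 4.}
We show by induction on $j$ that
\begin{equation}\label{eq:height}
h(L_j)\leq Ca\quad\text{for }0\leq j\leq l.
\end{equation}
For $j=0$ this follows from (iii), (iv) and Lemma \ref{lem:izumi}(a).

Let $j\geq1$, and let $p\colon W\to S$ be the fibration defined by $L_0+\dots+L_{j-1}$. The morphism $\pi$ and the morphisms given by $L_1,\dots,L_{j-1}$ factor through $p$. In particular, $L_0+\dots+L_{j-1}\sim p^*L$ for an ample Cartier divisor $L$ on $S$.

By rounding in a fixed basis of $N^1(T)_\Q$ consisting of ample Cartier divisors, write $M/s_j=M_1+M_2$, where $M_1$ is Cartier and $M_2$ is ample with class in a fixed bounded set. Now divide \eqref{eq:D} by $s_j$ and round down the coefficients of $L_1,\dots,L_{j-1}$. We obtain
$$D/s_j\sim_\Q p^*M_S+R,\quad\text{where }R=\pi^*M_2+t_1L_1+\dots+t_lL_l,$$
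the divisor $M_S$ is Cartier, $0\leq t_i\leq1$ for all $i$, and $t_j=1$. The class of $R$ lies in a fixed bounded set, and $h(R)\geq h(L_j)$ by (ii).

Apply Proposition \ref{pro:descent} to $D/s_j$ and $\mathcal V$. By (iv), the resulting divisor $0\leq D_S\sim M_S+cL$ satisfies $\lambda(D/s_j)\leq\lambda(p^*D_S)+Ca$. Then (i) and (iii) give
\begin{align*}
h(p^*M_S)+h(L_j)&\leq h(D/s_j)=\lambda(D/s_j)\leq h(p^*D_S)+Ca\\
&=h(p^*M_S)+c\,h(L_0+\dots+L_{j-1})+Ca.
\end{align*}
The term $h(p^*M_S)$ cancels, and \eqref{eq:height} follows.

\medskip

\emph{Step 5.}
Let $G$ be a general member of the basepoint free system $|L_0+\dots+L_l|$. It is big, since $D^\sharp$ is big and $\Theta$ is ample. Set $N:=\sum_Q\ord_Q(G)\rho_*Q\geq0$. As $u_i(G)=0$ for all $i$, by \eqref{eq:height} we have
$$v(N)=h(G)\leq Ca.$$

Write $\OO:=\OO_{X',x}$ and $\mathfrak a_t:=\mathfrak a_t(v)$, and let $\overline\OO$ be the integral closure of $\OO$ in $\C(W)$. Let $b$ be a sufficiently divisible positive integer and let $\phi\in\OO$ be an equation of $bN$. For $0\neq\sigma\in H^0(W,bG)$ we have $\ord_Q(\phi\sigma)\geq0$ whenever $x\in\rho(Q)$, and hence $\phi\sigma\in\overline\OO$. Moreover,
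$$u_1(\phi\sigma)=b\,v(N)+u_1(\ddiv\sigma+bG)\leq Cab$$
by Lemma \ref{lem:izumi}(a) and \eqref{eq:ui}. Therefore, for $t:=\lfloor Cab\rfloor+1$, multiplication by $\phi$ gives an injection
$$H^0(W,bG)\hookrightarrow\overline\OO/\mathfrak a_t\overline\OO.$$

The finite $\OO$-module $\overline\OO$ contains a free module of rank $e$ with torsion quotient, and $\mathfrak a_t$ contains the $t$-th power of the maximal ideal. Thus,
$$h^0(W,bG)\leq e\,\ell(\OO/\mathfrak a_t)+O(t^{n-1}).$$
Letting $b\to\infty$, we obtain $1\leq G^n\leq e(Ca)^n\vol(v)$, which proves the theorem.
\end{proof}

\section{Proofs of the main results}

Both main results are special cases of the following theorem, in which $K_X+\Delta$ need not be pseudoeffective.

\begin{thm}\label{thm:general}
Assume the cone conjecture for $K$-trivial varieties of dimension at most $d$.

Let $(X,\Delta)$ be a projective $\Q$-factorial klt pair, let $Z$ be a smooth projective model of the base of the maximal rationally connected fibration of $X$, and assume that $\kappa(Z)\geq\dim Z-d$. Suppose that there is a klt pair $(X,B)$ such that $K_X+B$ is pseudoeffective and $B$ is $\R$-linearly equivalent to a real linear combination of $K_X$ and the components of $\Delta$.

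Then the Cartier indices of all Weil divisors on all descendants of $(X,\Delta)$ are uniformly bounded, and every $(K_X+\Delta)$-MMP terminates.
\end{thm}

\begin{proof}
The divisor $B$ is tame by Lemma \ref{lem:tame}. A Calabi--Yau fibre of $(X,B)$ has total space birational to $X$, so it is polyhedral by Theorem \ref{thm:polyhedral}. By Theorem \ref{thm:volume}, the local volumes of all descendants are bounded from below by a positive constant. Hence the Cartier indices are bounded by \cite[Corollary 1.4]{XZ21}. A $(K_X+\Delta)$-MMP contains only finitely many divisorial contractions, and the flips which follow the last of them terminate by Proposition \ref{pro:shokurov}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Here $Z$ is a point. Apply Theorem \ref{thm:general} with $B=\Delta$ and $d=0$, in which case the assumption on the cone conjecture holds trivially.
\end{proof}

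\begin{proof}[Proof of Theorem \ref{thm:main2}]
Apply Theorem \ref{thm:general} with $B=\Delta$.
\end{proof}

\end{document}
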